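\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Par}{\mathcal P}
\newcommand{\B}{\mathcal B}
\begin{document}

\begin{center}
{\LARGE\bf Center conditions: The number of irreducible components}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the variety of plane polynomial differential equations of
degree $d$ with a center has at least $2^{d^2/1500}$ irreducible components
when $d$ is large. The constructions previously known to us give
$e^{O(\sqrt d)}$ components. A generic element of each of our components has
a rational first integral of degree at most $d$, and for components with this
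property the order $d^2$ of the exponent is optimal. The proof uses pencils
with three multiple fibers, Picard--Lefschetz theory and Melnikov functions
of arbitrary order. The same lower bound holds for the number of minimal
primes of the Bautin ideal and for the number of irreducible families needed
to list all real centers.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Denote by $\F(d)$ the vector space of 1-forms
\[
\omega=P(x,y)\,dy-Q(x,y)\,dx,\qquad P,Q\in\C[x,y],\quad \deg P,\deg Q\le d .
\]
Homogenization identifies $\F(d)$ with the space of homogeneous 1-forms on
$\C^3$ which have coefficients of degree $d+1$, annihilate the radial vector
field and leave the line at infinity invariant. We can therefore speak of
singular points and invariant lines of $\omega$ in $\PP^2$. A singular point
is \emph{nondegenerate} if both eigenvalues of the dual vector field are
nonzero. It is a \emph{center} if, in addition, there is a local holomorphic
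first integral with a Morse critical point there.

The forms $x\,dx+y\,dy+\cdots$ in $\F(d)$ with a center at the origin make up
an algebraic set $\mathcal C(d)$, the zero set of the Bautin ideal of focal
values (see \cite{IY}). Applying affine changes of coordinates, we see that
the forms with a center somewhere in $\C^2$ make up a constructible set. Its
closure is denoted by $\M(d)$. The center problem of Poincar\'e asks for the
irreducible components of $\M(d)$ or $\mathcal C(d)$. In this paper we ask
how many there are.

The case $d=2$ goes back to Dulac \cite{Dul}. For $d=3$ there are the
families of \.Zo\l\c adek \cite{Zol} and a heuristic count of components by
Graf von Bothmer and Kr\"oker \cite{BK}. In arbitrary degree, Ilyashenko
\cite{Ily} proved that the Hamiltonian equations form a component of $\M(d)$.
Movasati \cite{Mov2} proved that the logarithmic equations
$\sum\lambda_i\,df_i/f_i=0$ give a component for every partition of $d+1$;
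see also \cite{GM}. Zare \cite{Zar} obtained pull-back components, indexed by
factorizations of $d+1$. For foliations of $\PP^2$ there are components with
a first integral $F^p/G^q$ \cite{Mov1} and pull-back components \cite{ZT}.
To our knowledge, the best lower bound available from these results is
essentially the number of partitions of $d+1$, which is
$\exp((\pi\sqrt{2/3}+o(1))\sqrt d)$. Our main result shows that the number of
components is at least exponential in the number of coefficients of $\omega$.

\begin{theo}\label{main}
Let $d\ge 61$ and $k=\lfloor (d-7)/27\rfloor$. Then $\M(d)$ has at least
\begin{equation}\label{count}
2^{k(k-1)/2}\,(3d)^{-k}
\end{equation}
irreducible components whose generic element has a rational first integral of
degree at most $d$. For large $d$ this number exceeds $2^{d^2/1500}$.
\end{theo}

\begin{theo}\label{upper}
At most $3^{2(d+1)(d+2)}$ irreducible components of $\M(d)$ have a generic
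element with a rational first integral of degree at most $d$.
\end{theo}

Thus the number of these components is $2^{\Theta(d^2)}$. We have not
optimized the constants, and we prove no upper bound for the number of
\emph{all} components.

The components are distinguished by a combinatorial invariant. A
\emph{tournament} $T$ on $\{1,\dots,k\}$ is a choice of one arrow, $i\to j$
or $j\to i$, for each pair $\{i,j\}$. We say that $\omega$ \emph{has type}
$T$ if it has distinct invariant lines $\ell_1,\dots,\ell_k\subset\PP^2$ with
the following property: whenever $i\to j$, the point $\ell_i\cap\ell_j$ is a
nondegenerate singularity at which the eigenvalue along $\ell_i$ is twice the
eigenvalue along $\ell_j$. We realize each of the $2^{k(k-1)/2}$ tournaments
by a form with a center, in such a way that every deformation which keeps
\emph{one} center keeps the type. A form with a center has at most $3d$
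invariant lines, and this leads to (\ref{count}).

As in \cite{Ily,Mov1,Mov2}, monodromy carries the information given by one
center to other cycles of the fibers of the first integral. In the
Hamiltonian case the orbit of a vanishing cycle spans the homology of a
fiber. In our case it spans a subspace of codimension $k+1$. On the quotient,
the first nonzero Melnikov function gives holomorphic vector fields on
$\PP^1$. Each multiple fiber forces a zero of these vector fields, so three
multiple fibers force them to vanish.

In \S\ref{pencils} we construct the pencils and list the singularities of
their foliations. In \S\ref{monodromy} we compute the span of the orbit of a
vanishing cycle. In \S\ref{deform} we prove that the type persists. The two
theorems are proved in \S\ref{proofs}, which ends with the consequences for
real equations and the Bautin ideal. For the classical theorems of
Poincar\'e--Dulac, Poincar\'e--Lyapunov and Darboux we refer to \cite{IY}.

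\section{Pencils with three multiple fibers}\label{pencils}

Let $d$ and $k\ge2$ be as in Theorem \ref{main}. Choose
$m\in\{4k,\dots,4k+3\}$ such that $s=(d+k+m+2)/4$ is an integer, and put
$e=3s-2k-2m$. Since $d\ge 27k+7$, we have
\begin{equation}\label{degrees}
d=4s-k-m-2,\qquad s\ge m+4k,\qquad 3s\le d,\qquad e>s\ge16 .
\end{equation}
Fix a tournament $T$ and real linear forms $l_1,\dots,l_k$ defining distinct
lines in $\PP^2$, no three of them concurrent. Put $A=l_1\cdots l_k$, and let
$\Sigma_1$ be the set of \emph{vertices} $\{l_i=l_j=0\}$.

In local computations we dehomogenize by a linear form which does not vanish
at the given point. At the vertices we use a fixed real one. At the vertex of
an arrow $i\to j$ we take the coordinates $x=l_i$, $y=l_j$, and give them the
weights $1$ and $2$.

We use Bertini's theorem in the following form. Suppose that the differences
of the elements of an affine space of homogeneous polynomials have no common
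zero on a smooth quasi-projective variety. Then a generic element vanishes
transversally on that variety.

\begin{lem}\label{fg}
There are real homogeneous polynomials $g$ and $f$, of degrees $m$ and $s$,
with the following properties.
\begin{enumerate}
\item At each vertex, $g=y+2x^2$ and $f=y-x^2$ up to terms of order at
least $4$.
\item The curve $g=0$ is smooth and, outside $\Sigma_1$, transverse to the
lines. Each line contains a point of
$\Sigma_2:=\{A=g=0\}\setminus\Sigma_1$.
\item The curve $f=0$ is smooth and contains $\Sigma_2$. Outside $\Sigma_1$
it is transverse to the lines and to $g=0$. It meets each line at some point
outside $\Sigma:=\Sigma_1\cup\Sigma_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $A_i=A/l_i$, and $A_q=A/(l_il_j)$ for the vertex $q=\{l_i=l_j=0\}$. The
polynomial $A_q$ vanishes at every vertex except $q$. Hence a sum
$\sum_qA_q^4h_q$, with $\deg h_q=m-4k+8$, can be given arbitrary 3-jets at
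the vertices. These jets do not change when we add multiples of the $A_i^4$,
whose common zeros are exactly the vertices. Bertini's theorem gives the
smoothness and transversality in 2. The conditions are defined over $\R$, so
$g$ can be taken real. The vertices contribute at most $2(k-1)<m$ to the
intersection of $g=0$ with a line, so each line meets $\Sigma_2$.

For $q=\{l_i=l_j=0\}$, let $\rho_q$ be a product of $m$ linear forms which is
nonzero at $q$ and vanishes at the points of $\Sigma_2$ on $l_il_j=0$. It is
obtained by joining points of one line to points of the other. A sum
$\sum_qA_q^4\rho_qh_q$ of degree $s$ vanishes on $\Sigma_2$, and by
(\ref{degrees}) it can be given arbitrary 3-jets at the vertices. So the
polynomials $f$ which satisfy 1 and vanish on $\Sigma_2$ form a nonempty
affine space defined over $\R$. We may add to $f$ multiples of the $A_i^4g$
and the $A_i^4l_i$. These have no common zero outside $\Sigma$, and their
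differentials span the cotangent space at each point of $\Sigma_2$. A generic
real $f$ therefore has the smoothness and transversality in 3. Finally, $f$
and $g$ have the same intersection multiplicity with a line at each point of
$\Sigma$. These multiplicities add up to $m<s$.
\end{proof}

At a point of $\Sigma_2$ on $l_j=0$ we take as coordinates $x,y$ the constant
multiples of $l_j,g$ for which $f=x+y+\cdots$. Both have weight $1$.

\begin{lem}\label{noether}
There are real homogeneous polynomials $a,b$ such that
\begin{equation}\label{abc}
f^3=A^2a+g^2b .
\end{equation}
For every complex solution of (\ref{abc}), the part of lowest weight of
$A^2a$ is $-\frac{27}{4}x^2y^2$ at a point of $\Sigma_1$ and $x^2(x+3y)$ at a
point of $\Sigma_2$.
\end{lem}

\begin{proof}
By Max Noether's theorem, a solution exists if $f^3\in(A^2,g^2)$ in the
completed local ring of each point of $\Sigma$. Its real part is then a real
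solution. We use the identities
\begin{align*}
(y-x^2)^3&=-\tfrac{27}{4}x^2y^2+(y+2x^2)^2\,(y-\tfrac14x^2),\\
(x+y)^3&=x^2(x+3y)+y^2(3x+y).
\end{align*}
At a vertex, the first identity shows that
$f^3+\frac{27}4x^2y^2-g^2(y-\frac14x^2)$ has only terms of weight at least
$8$. The graded complete intersection $\C[x,y]/(x^2y^2,(y+2x^2)^2)$ has
Hilbert series
\[
\frac{(1-t^6)(1-t^4)}{(1-t)(1-t^2)},
\]
a polynomial of degree $7$. By successive approximation, every series of
weight at least $8$ is therefore $x^2y^2\alpha+g^2\beta$, with $\alpha$ of
weight at least $2$ and $\beta$ of weight at least $4$. This gives a local
solution with the stated lowest part. Two local solutions for $A^2a$ differ
by a multiple of $A^2g^2$, which has weight $10$.

At a point of $\Sigma_2$ we use the second identity in the same way. Every
monomial of degree at least $4$ is divisible by $x^2$ or $y^2$, and $A^2g^2$
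has order $4$.
\end{proof}

Fix a real solution $(a_0,b_0)$, and let $\Par$ be the space of homogeneous
polynomials of degree $e$. For $c\in\Par$ put $a=a_0+g^2c$, $b=b_0-A^2c$ and
\[
F_c=\frac{A^2a}{f^3}=1-\frac{g^2b}{f^3},\qquad
\omega_c=\frac{f^3\,d(A^2a)-A^2a\,d(f^3)}{f^2Ag}=\frac{f^4}{Ag}\,dF_c .
\]
The fibers of $F_c$ over $0,1,\infty$ have multiple components. By
(\ref{abc}), the form $\omega_c$ is polynomial. Its coefficients have degree
$4s-k-m-1=d+1$, and the lines $l_j=0$ are invariant. Taking $l_1=0$ as the
line at infinity, we regard $\omega_c$ as an element of $\F(d)$. Put
\[
U=\PP^2\setminus\{fgA=0\}.
\]
Since $F_c=F_0+cA^2g^2/f^3$ and $e\ge7$,
\begin{equation}\label{jets}
\text{$F_c$ can be given arbitrary 3-jets at any two distinct points of $U$.}
\end{equation}

The \emph{base points} of $F_c$ are the points where $f=A^2a=0$. Let $\Par_0$
be the set of $c$ satisfying the following conditions on the curve $f=0$,
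outside $\Sigma$:
\[
a\neq0\ \text{ where } A=0,\qquad b\ne0\ \text{ where } g=0,\qquad
a \text{ has simple zeros where } Ag\ne0 .
\]
By Bertini's theorem this is a nonempty Zariski open set. The conditions
depend only on $c$ modulo $f$.

A singular point is a \emph{linear node of weights} $(w_1,w_2)$ if in some
local coordinates the foliation is generated by
$w_1x\partial_x+w_2y\partial_y$, with $w_1,w_2$ coprime positive integers.

\begin{lem}\label{sing}
\begin{enumerate}
\item For $c\in\Par_0$, every base point is a linear node of $\omega_c$. The
weights are $(1,2)$ on $\Sigma_1$ and $(1,1)$ on $\Sigma_2$, and $\omega_c$
has type $T$.
\item There is a nonempty Zariski open set $\Par_1\subset\Par_0$ on which
the remaining singularities of $\omega_c$ are of two kinds. Those in $U$ are
nondegenerate critical points of $F_c$, with distinct critical values
different from $0,1$. The others are saddles on $Ag=0$, at which $F_c$ or
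$1-F_c$ equals $xy^2$ in suitable coordinates.
\end{enumerate}
In particular, for $c\in\Par_1$ all singularities in $\PP^2$ are
nondegenerate, and those with eigenvalue ratio $-1$ are exactly the critical
points of $F_c$ in $U$.
\end{lem}

\begin{proof}
1. At a vertex, the lowest parts of $A^2a$ and $f^3$ have weight $6$ and are
not proportional. Hence the numerator of $\omega_c$ has a lowest part of
weight $12$, and this part annihilates $x\partial_x+2y\partial_y$. The
denominator $f^2Ag$ has weight $9$. So the lowest part of $\omega_c$ has
weight $3$ and is a nonzero multiple of $x\,dy-2y\,dx$. The eigenvalue along
$x=l_i=0$ is thus twice the eigenvalue along $y=l_j=0$. There are two
separatrices, so the resonant term in the Poincar\'e--Dulac normal form is
zero, and the point is a linear node.

At a point of $\Sigma_2$ the corresponding weights are $6$ and $4$. The
linear part of $\omega_c$ is a nonzero multiple of $x\,dy-y\,dx$, and
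Poincar\'e's linearization theorem applies.

At any other base point take $x=f$. If $A=0$ there, take $y=A\sqrt a$; then
$F_c=y^2/x^3$. If $g=0$, take $y=g\sqrt b$; then $1-F_c=y^2/x^3$. In both
cases $\omega_c$ is a unit times $2x\,dy-3y\,dx$. If $Ag\ne0$, take $y=A^2a$;
then $F_c=y/x^3$, and $\omega_c$ is a unit times $x\,dy-3y\,dx$.

2. On $U$ the form $\omega_c$ is a unit times $dF_c$. The assertions there
follow from (\ref{jets}) by counting dimensions. Now consider a point outside
$U$ which is not a base point. On $f=0$ we have $1/F_c=x^3$, and $\omega_c$
does not vanish. On $A=0$ we have $F_c=y^2$ if $a\ne0$, and again $\omega_c$
does not vanish. For generic $c$, the zeros of $a$ on the lines are simple
outside $\Sigma$. At such a zero $F_c=xy^2$, and $\omega_c$ is a unit times
$y\,dx+2x\,dy$. On $g=0$ the argument is the same, with $1-F_c$ and $b$.
\end{proof}

\section{Monodromy of a vanishing cycle}\label{monodromy}

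Homology is taken with rational coefficients. For $c\in\Par_0$ and
$t\in\C\setminus\{0,1\}$, put
\[
L_{c,t}=\{z\in U\mid F_c(z)=t\}.
\]
By (\ref{abc}), the closure of $L_{c,t}$ in $\PP^2$ is obtained by adding the
base points.

These curves never degenerate at their ends. Indeed, fix $c_0\in\Par_0$ and
take a small ball around each base point, in the coordinates of Lemma
\ref{sing}. For $c$ near $c_0$, the foliation in the ball is generated by a
vector field close to $w_1x\partial_x+w_2y\partial_y$. Its real flow is
transverse to the boundary sphere, tends in negative time to the base point,
and preserves $F_c$. So every $L_{c,t}$ is transverse to the sphere, and its
part inside the ball is a collar.

By Ehresmann's theorem, the family $L_{c,t}$ is therefore locally trivial
near each smooth member. Moreover, Picard--Lefschetz theory applies to it as
to a proper family of curves with boundary (see \cite{AGV,Lam}).

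For $c\in\Par_1$, let $C_c$ consist of $0$, $1$ and the critical values of
$F_c$ in $U$. The groups $H_1(L_{c,t})$ form a local system on the connected
Zariski open set
\[
\B=\{(c,t)\in\Par_1\times\C\mid t\notin C_c\}.
\]
Let $p\in U$ be a critical point of $F_c$. We denote by
$V_p\subset H_1(L_{c,t})$ the span of the cycles obtained by transporting the
vanishing cycle of $p$ along all paths in $\C\setminus C_c$, with $c$ fixed.

\begin{theo}\label{orbit}
For $(c,t)\in\B$, the curve $L_{c,t}$ is connected. For every critical point
$p\in U$ of $F_c$, the sequence
\[
0\to V_p\to H_1(L_{c,t})\to H_1(U)\to0
\]
is exact.
\end{theo}

\begin{proof}
We first show that $V_p$ does not depend on $p$. By Lemma \ref{sing}, the
triples $(c,p,p')$, with $c\in\Par_1$ and $p\neq p'$ critical points of
$F_c$, form a finite unramified covering of $\Par_1$. The critical values do
not collide over $\Par_1$, so the truth of the equality $V_p=V_{p'}$ is
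locally constant on this covering. The covering is connected, because by
(\ref{jets}) it is Zariski open in an affine bundle over the complement of
the diagonal in $U\times U$. It is thus enough to find one triple with
$V_p=V_{p'}$.

By (\ref{jets}), some $F_{c_0}$ has a critical point of type $A_2$ in $U$,
with value different from $0,1$. For $c\in\Par_1$ near $c_0$, this point
splits into two critical points $p,p'$ whose vanishing cycles
$\delta,\delta'$ have intersection number $\pm1$. The monodromy around
$F_c(p')$ sends $\delta$ to $\delta\pm\delta'$. Hence $V_{p'}\subset V_p$,
and by symmetry they are equal.

We now write $V$ for $V_p$. It is a local subsystem on $\B$. So is the kernel
$K$ of $H_1(L_{c,t})\to H_1(U)$, and $V\subset K$ because the thimbles lie in
$U$. It suffices to prove the remaining assertions at one point of $\B$.

For this we use a second function on $U$. Fix $t$ and put
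\[
c_\lambda=c+\lambda f\,l_1^{\,e-s},\qquad
u=\frac{A^2g^2\,l_1^{\,e-s}}{f^2},\qquad \psi=\frac{t-F_c}{u}.
\]
The function $u$ has neither zeros nor poles on $U$, and
\begin{equation}\label{psi}
F_{c_\lambda}-t=u\,(\lambda-\psi).
\end{equation}
So the fibers of $\psi:U\to\C$ are the curves $L_{c_\lambda,t}$. By
(\ref{jets}) we can choose $c$ such that $(c,t)\in\B$ and $\psi$ has
nondegenerate critical points with distinct values.

Since $c_\lambda\equiv c$ modulo $f$, we have $c_\lambda\in\Par_0$ for
\emph{every} $\lambda\in\C$. Hence $\psi$ is locally trivial along the ends
of all its fibers. It follows that $U$ is obtained from
$L_{c,t}=\psi^{-1}(0)$, up to homotopy, by attaching 2-cells along vanishing
cycles of $\psi$. Therefore $L_{c,t}$ is connected, the map to $H_1(U)$ is
onto, and $K$ is spanned by the vanishing cycles of $\psi$.

It remains to see that these cycles lie in $V$. Let $z$ be a critical point
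of $\psi$ and $\lambda_0=\psi(z)$. By (\ref{psi}), $z$ is a nondegenerate
critical point of $F_{c_{\lambda_0}}$ with value $t$. For
$\lambda\neq\lambda_0$ near $\lambda_0$, the curve $L_{c_\lambda,t}$ meets a
small ball around $z$ in an annulus. The core of this annulus is a vanishing
cycle both of $\psi$ and of $F_{c_\lambda}$. We have $(c_\lambda,t)\in\B$ for
all but finitely many $\lambda$, and the paths defining the vanishing cycles
of $\psi$ can be chosen to avoid the exceptional values. So the core belongs
to $V$, and it stays in $V$ when transported to $\lambda=0$. Thus
$K\subset V$.
\end{proof}

\section{Deformations with a persistent center}\label{deform}

Fix $c\in\Par_1$ and write $F$, $L_t$, $C$ for $F_c$, $L_{c,t}$, $C_c$. The
curves $L_t$ with $t\in\C\setminus C$ will be called \emph{regular fibers}.
Let $\F_\epsilon$, $\epsilon\in(\C,0)$, be the foliations of $\PP^2$ given by
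a holomorphic arc in $\F(d)$ which starts at $\omega_c$.

\begin{theo}\label{rigid}
Suppose that $\F_\epsilon$ has a center for a sequence of nonzero values of
$\epsilon$ tending to $0$. Then, for all small $\epsilon$, it has type $T$
and a rational first integral of degree $3s$.
\end{theo}

Let $\gamma$ be a loop in a leaf of $\F_0$, and $\zeta$ a coordinate on a
transversal at its base point. Lifting $\gamma$ to the leaves of
$\F_\epsilon$ gives the deformed holonomy $h_\gamma(\zeta,\epsilon)$, which
is holomorphic in both variables. If $h_\gamma(\zeta,0)=\zeta$, the
\emph{order} of $\gamma$ is the order of $h_\gamma-\zeta$ in $\epsilon$,
possibly infinite. If the order is at least $\mu\ge1$, we write
\[
h_\gamma(\zeta,\epsilon)=\zeta+\epsilon^\mu M_\gamma(\zeta)+O(\epsilon^{\mu+1}).
\]
Moving $\gamma$ continuously through loops in leaves of $\F_0$ changes
$h_\gamma$ by analytic continuation and conjugation, so it does not change
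the order. Under a change of transversal or of coordinate, the Melnikov
function $M_\gamma$ transforms as the vector field $M_\gamma\partial_\zeta$.
It is also additive under composition of loops. For this way of using the
first nonzero Melnikov function, see \cite{GI,MN}.

From now on we assume the hypothesis of Theorem \ref{rigid}.

\begin{lem}\label{trivial}
Every loop in a leaf of $\F_0$ with trivial holonomy has trivial deformed
holonomy.
\end{lem}

\begin{proof}
Such a loop can be moved into a regular fiber, so it is enough to consider
loops in regular fibers. All of these have trivial holonomy for $\epsilon=0$.

The singularities of $\F_0$ are nondegenerate, so those of $\F_\epsilon$ are
their holomorphic continuations. One of them, say $p(\epsilon)$, is a center
for a sequence $\epsilon_n\to0$. By Lemma \ref{sing}, $p=p(0)$ is a critical
point of $F$ in $U$. Write $F=F(p)+xy$ near $p$, and let
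$\delta=\{|x|=r,\ y=0\}$. The separatrices of $p(\epsilon)$ depend
holomorphically on $\epsilon$. So $h_\delta(\cdot,\epsilon_n)$ is the
holonomy of a separatrix of a center, which is the identity. By the identity
theorem, $\delta$ has infinite order. The same is then true of the vanishing
cycle of $p$ and of all its transports.

Suppose that some loop in a regular fiber has finite order, and let $\mu$ be
the least such order. Parameterize the transversals by $t=F$. Then
$\gamma\mapsto M_\gamma(t)$ is a linear function on $H_1(L_t)$ which vanishes
on $V_p$. By Theorem \ref{orbit},
\[
M_\gamma(t)=\langle\xi(t),\gamma\rangle,\qquad \xi(t)\in H^1(U,\C),
\]
where $\xi$ is holomorphic and single-valued on $\C\setminus C$. We shall
show that $\xi=0$, which contradicts the choice of $\mu$.

Let $q\in\Sigma$, and take coordinates in which $\F_0$ is the linear node of
weights $(1,w)$, where $w\in\{1,2\}$. Through each point $z=(x,y)\neq q$ near
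$q$ passes the loop
\[
\gamma_z(\theta)=(e^{i\theta}x,e^{iw\theta}y),\qquad 0\le\theta\le2\pi .
\]
It lies in a leaf and has trivial holonomy. It can be moved into a regular
fiber, so its order is at least $\mu$. For $z\in U$, its class
$\gamma_q\in H_1(U)$ does not depend on $z$. Consider the vector field
\[
v_q=\langle\xi(t),\gamma_q\rangle\,\partial_t\qquad\text{on }\C\setminus C .
\]
Let $\zeta$ be a coordinate on a transversal at any point $z\ne q$ near $q$,
with $\zeta=0$ at $z$. For small $\zeta\ne0$ we have
\begin{equation}\label{push}
v_q(F(\zeta))=dF\big(M_{\gamma_z}(\zeta)\,\partial_\zeta\big),
\end{equation}
where $F$ is regarded as a map to $\PP^1$. The function $M_{\gamma_z}$ is
holomorphic at $\zeta=0$. Since $q$ is a base point, $F(z)$ can be any point
of $\PP^1$. So (\ref{push}) shows that $v_q$ extends holomorphically to
$\PP^1$. The curves $A=0$, $g=0$ and $f=0$ all pass through $q$, and $dF$
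vanishes along each of them. Taking $z$ on these curves, we find that $v_q$
vanishes at $0$, $1$ and $\infty$. Hence $v_q=0$.

Now represent $\xi(t)$ by a logarithmic form
\[
\alpha\frac{df}{f}+\beta\frac{dg}{g}+\sum_j\lambda_j\frac{dl_j}{l_j},
\qquad s\alpha+m\beta+\sum_j\lambda_j=0 .
\]
If $q\in\Sigma_2$ lies on $l_j=0$, then $f$, $g$ and $l_j$ each wind once
along $\gamma_q$. Every line contains such a point, so
\[
\alpha+\beta+\lambda_j=0,\qquad j=1,\dots,k .
\]
At the vertex of an arrow $i\to j$, the winding numbers of $f,g,l_i,l_j$ are
$2,2,1,2$, so
\[
2\alpha+2\beta+\lambda_i+2\lambda_j=0 .
\]
These equations give $\alpha+\beta=0$ and $\lambda_1=\dots=\lambda_k=0$.
Then $(s-m)\alpha=0$, and so $\xi(t)=0$.
\end{proof}

\begin{lem}\label{node}
On a fixed neighborhood of each base point, $\F_\epsilon$ is carried to
$\F_0$ by a biholomorphism which tends to the identity as $\epsilon\to0$.
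\end{lem}

\begin{proof}
On a ball around the point, let $X_\epsilon$ generate $\F_\epsilon$, with
$X_0=w_1x\partial_x+w_2y\partial_y$. The flow $R_\theta=\exp(i\theta X_0)$ has
period $2\pi$. Apply Lemma \ref{trivial} to its orbits. It shows that, for
$z$ in a spherical shell, the point $\exp(2\pi iX_\epsilon)(z)$ lies in the
same plaque as $z$. Thus
\[
\exp(2\pi iX_\epsilon)(z)=\exp\big(\tau(z,\epsilon)X_\epsilon\big)(z)
\]
for a unique small $\tau$, which is holomorphic and vanishes for
$\epsilon=0$. The left side commutes with the flow, so $X_\epsilon\tau=0$. By
Hartogs' theorem, $\tau$ extends to the ball. Every leaf there accumulates at
the singular point, so $\tau$ depends only on $\epsilon$.

Therefore $R^\epsilon_\theta=\exp\big(\theta(i-\tau/2\pi)X_\epsilon\big)$ has
period $2\pi$ in $\theta$. The average
$\frac1{2\pi}\int_0^{2\pi}R_{-\theta}\circ R^\epsilon_\theta\,d\theta$ is
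holomorphic, is close to the identity, and conjugates $R^\epsilon_\theta$ to
$R_\theta$. Hence it carries $\F_\epsilon$ to $\F_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\ell$ be one of the lines $l_j=0$. Let $\ell^\circ$ be the compact
surface obtained by removing from $\ell$ small discs around the singular
points. On a transversal to $\ell^\circ$ we have $F=\zeta^2$, so the holonomy
group of $\ell^\circ$ is contained in $\{\zeta\mapsto\pm\zeta\}$. It is not
trivial, because by Lemma \ref{fg} the line contains a base point at which
$F=y^2/x^3$.

By Lemma \ref{trivial}, the deformed holonomy group also has order two. Its
generator $-\zeta+O(\epsilon)$ has a unique small fixed point. The leaf of
$\F_\epsilon$ through this point thus contains a copy $\ell^\circ_\epsilon$
of $\ell^\circ$, close to $\ell^\circ$.

Each boundary circle of $\ell^\circ_\epsilon$ bounds an invariant analytic
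disc through the nearby singular point. At a base point this follows from
Lemma \ref{node}. At a saddle, where $F=xy^2$, the holonomy of the boundary
circle is the involution. Its unique fixed point must then lie on the
deformed separatrix. Adding these discs, we obtain a compact analytic curve
$\ell_\epsilon$ invariant by $\F_\epsilon$. It meets a fixed general line
once, so it is a line.

The $k$ lines obtained in this way meet in pairs at the continuations of the
vertices. By Lemma \ref{node}, the eigenvalue ratios at these points are
unchanged. So $\F_\epsilon$ has type $T$.

Apply the same construction to a regular fiber. It is connected, its closure
contains no singularities except base points, and its deformed holonomy group
is trivial. Hence every point of a small transversal lies on an irreducible
invariant curve of $\F_\epsilon$ of degree $3s$. By Darboux's theorem, a
foliation with infinitely many invariant algebraic curves has a rational
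first integral. We may choose it with irreducible generic fiber. All but
finitely many of our curves are then fibers, so its degree is $3s$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{upper}}\label{proofs}

\begin{lem}\label{few}
A form $\omega\in\F(d)$ with a center has type $T$ for at most $(3d)^k$
tournaments $T$.
\end{lem}

\begin{proof}
Let $X=P\partial_x+Q\partial_y$. The polynomial $P\,X(Q)-Q\,X(P)$ has degree
at most $3d-1$ and vanishes on every invariant line in $\C^2$. It is not
zero: in affine coordinates in which $X$ is a constant multiple of
$-y\partial_x+x\partial_y+\cdots$, its lowest part is a nonzero multiple of
$x^2+y^2$. Counting the line at infinity, there are at most $3d$ invariant
lines. An ordered $k$-tuple of them determines at most one tournament.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each tournament $T$, carry out the construction of \S\ref{pencils},
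choose $c\in\Par_1$ and put $\omega_T=\omega_c$. By (\ref{jets}), we can take
$c$ real and such that $F_c$ has a nondegenerate local minimum at a real
point of $U$. Indeed, this is a nonempty open condition on real $c$, and the
real points of $\Par_1$ are dense among the real points of $\Par$. Thus
$\omega_T$ is real and has a real center. In particular $\omega_T\in\M(d)$.

Let $E_T\subset\F(d)$ be the set of forms which have type $T$ and a rational
first integral of degree at most $d$. It is constructible by Chevalley's
theorem. Let $Y$ be an irreducible component of $\M(d)$ containing
$\omega_T$. It has a dense Zariski open subset $Y^\circ$ consisting of forms
with a center.

We claim that $E_T\cap Y$ is Zariski dense in $Y$. Otherwise there is a
holomorphic arc in $Y$ which starts at $\omega_T$ and lies in
$Y^\circ\setminus E_T$ for $\epsilon\ne0$. Since $3s\le d$, this contradicts
Theorem \ref{rigid}.

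Being constructible, $E_T\cap Y$ contains a dense Zariski open subset of $Y$.
So a generic element of $Y$ has a center and lies in $E_T$ simultaneously for
all $T$ with $\omega_T\in Y$. By Lemma \ref{few}, there are at most $(3d)^k$
such $T$. There are $2^{k(k-1)/2}$ tournaments, and this gives (\ref{count}).
The binary logarithm of (\ref{count}) is $d^2/1458-O(d\log d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $W$ be the set of triples $(\omega,R,S)$ such that $\omega\in\F(d)$, the
polynomials $R,S$ have degree at most $d$, and
\[
\omega\wedge(S\,dR-R\,dS)=0 .
\]
It is defined by cubic equations in $N=2(d+1)(d+2)$ variables. By the
B\'ezout inequality, such a set has at most $3^N$ irreducible components,
whatever the number of equations (see \cite{HS}).

Let $Y$ be a component of $\M(d)$ as in the statement. There is a component
$W'$ of $W$ such that the triples of $W'$ with $R,S$ linearly independent
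project onto a set containing a Zariski dense subset of $Y$. Choose such a
triple for which $\omega$ has a center. For nearby triples in $W'$, the
continuation of this center is a nondegenerate singularity with the
meromorphic first integral $R/S$. Its eigenvalue ratio is therefore rational,
and by continuity it equals $-1$. Such a point has only two separatrices, so
$R/S$ has no indeterminacy there. By the Poincar\'e--Lyapunov theorem it is a
center.

Hence the closure of the projection of $W'$ is an irreducible subset of
$\M(d)$ containing $Y$, and so it equals $Y$. Distinct components $Y$ thus
come from distinct components $W'$.
\end{proof}

{\bf Real centers and the Bautin ideal.}
In computations one places the center at the origin and decomposes the zero
set $\mathcal C(d)$ of the focal values. Often only the real points are of
interest. Our lower bound survives both restrictions.

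\begin{coro}
Let $d$ and $k$ be as in Theorem \ref{main}. At least
$2^{k(k-1)/2}(3d)^{-k}$ irreducible subvarieties of $\mathcal C(d)$ are
needed to cover its real points. In particular, the Bautin ideal in degree
$d$ has at least this many minimal primes over $\C$.
\end{coro}

\begin{proof}
A real affine change of coordinates and multiplication by a real constant
turn each $\omega_T$ into a real point of $\mathcal C(d)$. Let $Y$ be any
irreducible subvariety of $\mathcal C(d)$ through this point. Every element
of $Y$ has a center. So the argument with arcs in the proof of Theorem
\ref{main} shows that a generic element of $Y$ has type $T$. By Lemma
\ref{few}, the same $Y$ occurs for at most $(3d)^k$ tournaments.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko,
\emph{Singularities of Differentiable Maps, Vol. II}, Birkh\"auser, 1988.

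\bibitem{BK} H.-C. Graf von Bothmer, J. Kr\"oker, A survey of the Poincar\'e
center problem in degree 3 using finite field heuristics, arXiv:1012.3402.

\bibitem{Dul} H. Dulac, D\'etermination et int\'egration d'une certaine classe
d'\'equations diff\'erentielles ayant pour point singulier un centre,
\emph{Bull. Sci. Math.} 32 (1908).

\bibitem{GI} L. Gavrilov, I. D. Iliev, The displacement map associated to
polynomial unfoldings of planar Hamiltonian vector fields,
\emph{Amer. J. Math.} 127 (2005).

\bibitem{GM} L. Gavrilov, H. Movasati, Smooth points of the space of plane
foliations with a center, arXiv:2203.04019.

\bibitem{HS} J. Heintz, C.-P. Schnorr, Testing polynomials which are easy to
compute, \emph{Proc. 12th ACM Symposium on Theory of Computing}, 1980.

\bibitem{Ily} Yu. S. Ilyashenko, The origin of limit cycles under perturbation
of the equation $dw/dz=-R_z/R_w$, where $R(z,w)$ is a polynomial,
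\emph{Mat. Sb.} 78 (1969).

\bibitem{IY} Yu. Ilyashenko, S. Yakovenko, \emph{Lectures on Analytic
Differential Equations}, Amer. Math. Soc., 2008.

\bibitem{Lam} K. Lamotke, The topology of complex projective varieties after
S. Lefschetz, \emph{Topology} 20 (1981).

\bibitem{Mov1} H. Movasati, Abelian integrals in holomorphic foliations,
\emph{Rev. Mat. Iberoamericana} 20 (2004); arXiv:math/0203062.

\bibitem{Mov2} H. Movasati, Center conditions: rigidity of logarithmic
differential equations, \emph{J. Differential Equations} 197 (2004);
arXiv:math/0205068.

\bibitem{MN} H. Movasati, I. Nakai, Commuting holonomies and rigidity of
holomorphic foliations, arXiv:0802.3098.

\bibitem{Zar} Y. Zare, Center conditions: pull back of differential equations,
arXiv:1708.06043.

\bibitem{ZT} Y. Zare, S. Tanab\'e, Brieskorn module and center conditions:
pull-back of differential equations in projective space, arXiv:2009.06771.

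\bibitem{Zol} H. \.Zo\l\c adek, Remarks on the classification of reversible
cubic systems with center, \emph{Topol. Methods Nonlinear Anal.} 8 (1996).

\end{thebibliography}
\end{document}
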